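\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}[section]
\newtheorem{Thm}{Theorem}
\numberwithin{equation}{section}

\def\obs{\medskip\noindent{\bf Remark: }}
\def\lie#1{\mathfrak{#1}}
\def\hlie#1{\widehat{\mathfrak{#1}}}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\F{\mathcal F}
\def\M{\mathcal M}
\def\B{\mathcal B}
\def\cS{\mathcal S}
\def\cO{\mathcal O}
\def\cH{\mathcal H}
\def\bV{\mathbf V}
\def\bM{\mathbf M}
\def\bG{\mathbf G}
\def\cb{\mathsf b}
\def\la{\lambda}
\def\La{\Lambda}
\def\ga{\gamma}
\def\ip#1{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
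\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Elliptic Central Characters and the Plancherel Formula\\ for Quantum Affine Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In this paper we prove the Plancherel theorem at level zero for an untwisted quantum affine algebra $U=U_q(\hlie g)$, with $0<q<1$. The spectrum consists of the tensor products
$$W(z)=V_{i_1}(z_1)\otimes\dots\otimes V_{i_n}(z_n),\qquad |z_1|=\dots=|z_n|=1,$$
of fundamental representations. The Plancherel density is a product of elliptic central characters, the functions $\xi_{ij}$ which Etingof and Moura \cite{EM} introduced to label the blocks of finite dimensional representations.

Section 1 contains the facts we need about unitary representations of $U$.

In Section 2, we define the Plancherel measure and state the results precisely. The first concerns Lusztig's inner product on the modified algebra $\dot U=\bigoplus_\mu \dot U1_\mu$, which serves as the regular representation. Let $\chi=\prod_{\alpha>0}(1-q^{2(\rho,\alpha)})^{-{\rm mult}\,\alpha}$, the product being over the positive roots of $\hlie g$, and let $\xi_i>0$ be the constants in \eqref{e:xi}.

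\begin{Thm}\label{T1}
For every weight $\mu$ of level zero and all $x,y\in U$,
$$(x1_\mu,y1_\mu)=\frac{q^{-(\mu,\mu)}}{\chi}\sum_{n\ge0}\frac1{n!}\sum_{i_1,\dots,i_n}\oint \tr\big(1_\mu x^*y\,|_{W(z)}\big)\prod_{a<b}\xi_{i_ai_b}\Big(\frac{z_a}{z_b}\Big)\prod_{a=1}^n\frac{\xi_{i_a}\,dz_a}{2\pi\sqrt{-1}\,z_a}.$$
The integrals are over the unit torus, and the series converges absolutely.
\end{Thm}

This is the limit of the following theorem as $\La,\La'\to\infty$.

\begin{Thm}\label{T2}
Let $\La,\La'$ be dominant integral weights of the same level. Let $V(\La)$ and $V(-\La')$ be the corresponding highest and lowest weight modules. The Hilbert space completion of $V(\La)\otimes V(-\La')$ is unitarily equivalent to
$$\bigoplus_{n\ge0}\ \bigoplus_{i_1\le\dots\le i_n}\int^\oplus W(z)\otimes\C^{N}\,dz .$$
Here $z$ runs over the unit torus modulo permutations of equal factors, and $dz$ is Lebesgue measure. The multiplicity $N$ is the number of restricted paths from $\La'$ to $\La$ in the crystal of $V_{i_1}\otimes\dots\otimes V_{i_n}$.
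\end{Thm}

The equivalence is given explicitly in Theorem \ref{t:main}.

In Section 3, we write out the case $\lie g=\lie{sl}_2$. At level one, $V(\La)\otimes V(-\La')$ is the space of states proposed for the antiferromagnetic XXZ chain by Davies, Foda, Jimbo, Miwa and Nakayashiki. Theorem \ref{T2} is then the conjectured completeness of its multiparticle states \cite{DFJMN,JM}. At higher level, the multiplicities are those predicted in \cite{R,IIJMNT}. To our knowledge, completeness had been proved only at $q=0$, that is, for crystals. This was done for $\lie{sl}_2$ in \cite{DFJMN,IIJMNT}, and in general by Kashiwara and Beck--Nakajima \cite{K1,K2,BN}. For generic $q$, the results of \cite{BN} give a filtration of the uncompleted module, and they determine the inner product modulo $q$. (For the role of this inner product in type $A$, see also \cite{Mc}.)

The remaining sections contain the proof, which is the same for all types.

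In Section 4, we find the asymptotics of the two point function of vertex operators. The tool is a form of the difference equation of \cite{FR1,ABRR}, and this is where the scalar factor of the R-matrix enters.

In Section 5, we prove the orthogonality relations. The point is that suitably normalized Lusztig operators are contractions, so a norm can be computed after a large translation in the affine Weyl group. Reading a Plancherel density off the asymptotics at infinity is an idea of Harish-Chandra; for affine Hecke algebras the Plancherel theorem is due to Opdam \cite{O}.

In Section 6, we prove completeness. The theory of crystal bases shows that the part of the spectrum we might have missed has mass $O(q^\infty)$ as $q\to0$. In the limit $\La\to\infty$ this mass is holomorphic in $q$, so it vanishes, and we deduce that it vanishes for every $\La$.

\section{Unitary Representations of Quantum Affine Algebras}

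Let $\lie g$ be a complex simple Lie algebra of rank $r$, with fundamental weights $\omega_1,\dots,\omega_r$. Let $\hlie g$ be its untwisted affinization, including the central extension, with simple roots $\alpha_0,\dots,\alpha_r$ and coroots $h_0,\dots,h_r$. Short roots have $(\alpha,\alpha)=2$. We put $d_i=(\alpha_i,\alpha_i)/2$ and $q_i=q^{d_i}$. Weights are taken modulo the null root $\delta$, so weights of level zero are weights of $\lie g$. Let $\rho$ be the sum of the fundamental weights of $\hlie g$. For $\ga=\sum\ga_i\alpha_i$ with all $\ga_i\in\mathbb Z_{\ge0}$, we write $|\ga|=(\rho,\ga)$ and $\deg\ga=\ga_0$.

We follow the conventions of \cite{K2}, which are conveniently collected in \cite[\S2]{NS}. The algebra $U$ has generators $e_i,f_i,t_i^{\pm1}$ for $0\le i\le r$, and
$$\Delta(e_i)=e_i\otimes t_i^{-1}+1\otimes e_i,\qquad \Delta(f_i)=f_i\otimes1+t_i\otimes f_i,\qquad\Delta(t_i)=t_i\otimes t_i.$$
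After rescaling the generators by the $t_i^{\pm1}$, this is the opposite of the coproduct in \cite{EM}. It commutes with the antilinear anti-involution
$$e_i^*=q_i^{-1}t_i^{-1}f_i,\qquad f_i^*=q_i^{-1}t_ie_i,\qquad t_i^*=t_i.$$
We work over $\C$, with $0<q<1$. Our modules are specializations of modules over $\Q(q)$. A vector is called {\it rational} if it comes from a vector over $\Q(q)$; it is then defined for all small $q$.

An integrable module $M=\bigoplus M[\mu]$ is {\it unitary} if it has a positive definite Hermitian form, antilinear in the first argument, for which $x^*$ is adjoint to $x$. Tensor products of unitary modules are unitary.

Fix $i$. An integrable module is spanned by $i$-strings $u_k=f_i^{(k)}u_0$, $0\le k\le l$, where $e_iu_0=0$ and $t_iu_0=q_i^lu_0$. In a unitary module,
\begin{equation}\label{e:string}
\|u_{k+1}\|^2=\frac{1-q_i^{2(l-k)}}{1-q_i^{2(k+1)}}\,\|u_k\|^2,\qquad\text{so that}\qquad\|u_k\|=\|u_{l-k}\|.
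\end{equation}

\begin{defn}
A {\it string operator} is an operator defined on all integrable modules by a rule $u_k\mapsto\sum_{k'}c_{l,k,k'}u_{k'}$. Let $\B$ be the algebra generated by the projections to weight spaces and by those string operators, for all $i$, which are bounded on unitary modules.
\end{defn}

The algebra $\B$ is closed under $*$ and commutes with $U$-homomorphisms. We have $\B x=Ux$ for every vector $x$ of an integrable module. Unlike $U$, the algebra $\B$ acts on Hilbert space completions. A bounded operator between completions or direct integrals is called an {\it intertwiner} if it commutes with $\B$.

By \eqref{e:string}, the Kashiwara operators $\tilde e_i,\tilde f_i$ lie in $\B$ and have norm at most $(1-q^2)^{-1/2}$. Lusztig's operator $T_i$ and its adjoint,
\begin{equation}\label{e:T}
T_iu_k=(-1)^{l-k}q_i^{(l-k)(k+1)}u_{l-k},\qquad T_i^*u_k=(-1)^kq_i^{k(l-k+1)}u_{l-k},
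\end{equation}
also lie in $\B$, and {\it have norm at most $1$}. By \cite[5.3.4]{L},
\begin{equation}\label{e:Ttensor}
T_i(x\otimes y)=T_ix\otimes T_iy\qquad\text{if }f_ix=0 .
\end{equation}

Let $U^-=\bigoplus U^-_\nu$ be the subalgebra generated by the $f_i$, with $f_i\in U^-_{\alpha_i}$. For a dominant integral weight $\La$, let $V(\La)$ be the irreducible module with highest weight vector $u_\La$. We say that $V(\La)_\ga=U^-_\ga u_\La$ has {\it depth} $|\ga|$. The Chevalley involution commutes with $*$, and gives an isometry $x\mapsto x^\vee$ from $V(\La)$ to the lowest weight module $V(-\La)$. We use it to define depth in $V(-\La)$.

We give $V(\La)$ its invariant form with $\|u_\La\|=1$, and $U^-$ Lusztig's form with $(f_i,f_i)=(1-q_i^2)^{-1}$. These forms are nondegenerate when $q$ is not a root of unity, and positive near $q=0$. So they are positive definite for $0<q<1$. Sums such as $\sum_{\theta\in U^-_\nu}$ and $\sum_{x\in V(\La)_\ga}$ will always be over real orthonormal bases.

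In this notation, the quantum Casimir operator and the R-matrix look as follows.

\begin{lem}\label{l:casimir}\hfill
\begin{enumerate}
\item Let $c(\ga)=2(\La+\rho,\ga)-(\ga,\ga)$, and let $q^c$ act on $V(\La)_\ga$ by $q^{c(\ga)}$. Then $c(\ga)\ge2|\ga|$ whenever $V(\La)_\ga\neq0$, and
$$\sum_\nu\sum_{\theta\in U^-_\nu}\theta\,q^c\,\theta^*=1\qquad\text{on }V(\La).$$
\item Let $\cS$ be the inverse of the universal R-matrix, so that $\Delta(x)\cS=\cS\Delta^{op}(x)$. For weight vectors $x,y$ in modules of level zero,
$$\cS(x\otimes y)=\sum_\nu q^{-(\wt x,\,\wt y+\nu)}\sum_{\theta\in U^-_\nu}\theta x\otimes\theta^*y .$$
\end{enumerate}
\end{lem}

\begin{proof}
The inequality is the standard bound $(\La-\ga,\La-\ga)\le(\La,\La)$. The identities are versions of \cite[6.1.7, 4.1.2]{L}, and the normalizations can be checked as follows. Let $\partial_i,\partial_i'$ be adjoint to left and right multiplication by $f_i$ on $U^-$. For $\theta\in U^-_\nu$,
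$$f_i^*\theta=q^{-(\alpha_i,\nu)}\theta f_i^*+\partial_i\theta-q^{(\alpha_i,\nu-\alpha_i)}t_i^2\,\partial_i'\theta .$$
Take adjoints, and use $\sum\theta\otimes\partial_i\theta=\sum f_i\theta\otimes\theta$ and $\sum\theta\otimes\partial_i'\theta=\sum\theta f_i\otimes\theta$. In each case the terms containing $\theta f_i$ cancel. We find that the operator in (a) commutes with all $f_i$, and it clearly fixes $u_\La$. We also find that the operator in (b) satisfies $\Delta(f_i)\cS=\cS\Delta^{op}(f_i)$, which determines it from its term with $\nu=0$.
\end{proof}

From now on $\La,\La'$ are dominant integral weights of the same level, and
$$\F=V(\La)\otimes V(-\La'),\qquad v=u_\La\otimes u_{\La'}^\vee,\qquad\mu=\La-\La'.$$
We write $\overline\F$ for the Hilbert space completion. The module $\F$ is generated by $v$. For any integrable module $M$, evaluation at $v$ identifies $\Hom_U(\F,M)$ with
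$$\M(M)=\{m\in M[\mu]\,;\ e_i^{\La'(h_i)+1}m=0\text{ for }0\le i\le r\}$$
(see \cite[23.3, 31.2]{L}). Let $\pi_m:\F\to M$ be the homomorphism with $\pi_mv=m$. The map $\varphi_m:V(\La)\to M$ given by $\varphi_m(x)=\pi_m(x\otimes u^\vee_{\La'})$ is $U^-$-linear.

Let $\F_k$, $v_k$ be defined as $\F$, $v$, for the pair $(\La+k\rho,\La'+k\rho)$. Lusztig's inner product is \cite[26.2.3]{L}
\begin{equation}\label{e:lusztig}
(x1_\mu,y1_\mu)=\lim_{k\to\infty}(xv_k,yv_k).
\end{equation}

The completion of $V(\La')\otimes V(-\La')$ contains the vector
$$\Omega=\sum_\ga(-1)^{\sum\ga_i}q^{|\ga|}\sum_{x\in V(\La')_\ga}x\otimes x^\vee,\qquad\|\Omega\|^2=\chi_{\La'}:=\sum_\ga q^{2|\ga|}\dim V(\La')_\ga.$$
It is $U$-invariant, by $\Delta(f_i)=f_i\otimes1+q_i\Delta(t_i)(1\otimes e_i^*)$ and the similar formula for $e_i$. Since $\chi=\sum_\nu q^{2|\nu|}\dim U^-_\nu$, we have $\chi_{\La'}\le\chi<\infty$. Moreover $\chi_{\La'+k\rho}\to\chi$ as $k\to\infty$, both for fixed $q$ and as power series in $q$.

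\begin{lem}\label{l:D}
The homomorphism $D_k:\F_k\to\F$ with $D_kv_k=v$ has norm at most $\chi^{1/2}$.
\end{lem}

\begin{proof}
Embed $\F_k$ isometrically in $V(\La)\otimes V(k\rho)\otimes V(-k\rho)\otimes V(-\La')$, and pair the two middle factors with their invariant vector.
\end{proof}

\section{Tempered Representations and the Plancherel Measure}

For a module $V$ of level zero, $V(z)$ is obtained by replacing $e_0,f_0$ by $ze_0,z^{-1}f_0$. Let $V_i$, $1\le i\le r$, be the fundamental representation with a global basis constructed in \cite{K2}, shifted by a sign which is specified below. It has an invariant form, which is positive for small $q$ \cite{N,BN}. Since $V_i$ is irreducible for all $0<q<1$ (see \cite{FM}), the form never degenerates. So $V_i(z)$ is unitary when $|z|=1$.

Define a symmetric $r\times r$ matrix $A(q)$ by
$$\big(A(q)^{-1}\big)_{ij}=\frac{q^{-(\alpha_i,\alpha_j)}-q^{(\alpha_i,\alpha_j)}}{(q_i^{-1}-q_i)(q_j^{-1}-q_j)} .$$
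In the notation of \cite{EM}, $A(q)=(q^{-1}-q)M(q)$. We have $A(0)=1$, and $A(q)$ is holomorphic and invertible for $|q|<1$ (see the appendix of \cite{EM}). Hence it is positive definite for $0\le q<1$. Put
$$f_{ij}(z)=\exp\Big(-\sum_{k>0}A_{ij}(q^k)\frac{z^k}k\Big)=(1-z)^{\delta_{ij}}g_{ij}(z).$$
Then $g_{ij}$ is holomorphic and nonzero for $|z|<q^{-1}$. We will use the following results of \cite{FR2,FM,K2}; see also \cite[\S5]{EM}.

\begin{prop}\label{p:R}\hfill
\begin{enumerate}
\item On $V_i(z)\otimes V_j(z')$ we have, as power series in $z'/z$,
$$\cS=q^{-(\omega_i,\omega_j)}f_{ij}(z'/z)^{-1}\,\bar\cS_{ij}(z'/z).$$
Here $\bar\cS_{ij}(z)$ fixes the product of the highest weight vectors. It is rational in $q$ and $z$, and its poles in $z$ have modulus $q^{-k}$ with $k\ge2$.
\item If all $|z_a|=1$, then $V_{i_1}(z_1)\otimes\dots\otimes V_{i_n}(z_n)$ is irreducible. Up to isomorphism it does not depend on the order of the factors.
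\end{enumerate}
\end{prop}

\obs In \cite{FR2} the $V_i$ are normalized by their Drinfeld polynomials. For the modules of \cite{K2}, the scalar in (a) therefore has argument $a_jz'/a_iz$ for some constants $a_i$. By Lemma \ref{l:casimir}(b) this scalar is symmetric in $i,j$, so $a_i=\pm a_j$. These are the signs we have absorbed into the $V_i$.

\medskip
We call the modules in (b) {\it tempered}. Put
\begin{equation}\label{e:xi}
\xi_{ij}(z)=q^{2(\omega_i,\omega_j)}f_{ij}(z)f_{ij}(z^{-1}),\qquad\xi_i=q^{(\omega_i,\omega_i)}g_{ii}(1).
\end{equation}
The function $\xi_{ij}$ is the elliptic central character of $V_j$ evaluated on $V_i$ \cite{EM}. The zeros of $\prod_a\xi_{ii_a}(u/z_a)$ on $|u|=1$ are the $z_a$ with $i_a=i$, each counted twice. So a tempered module is determined by its elliptic central character, and each block contains at most one of them.

Let $\la=\sum\la_i\omega_i=\omega_{i_1}+\dots+\omega_{i_n}$ be a dominant weight of $\lie g$, with $i_1\le\dots\le i_n$. The modules $W(z)=W_\la(z)$, for $z$ in the unit torus $\T^n$, have a common underlying space $W=W_\la$ and a common inner product $\ip{\ ,\ }$. Let $w_\la\in W$ be the product of the unit highest weight vectors.

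Regard $\T^n$ as a maximal torus in the product of the unitary groups ${\rm U}(\la_i)$. Let $\cO$ be the ring of Laurent polynomials invariant under the Weyl group $\prod S_{\la_i}$, and let $X_\la\subset\T^n$ be a Borel fundamental domain. Let $[dz]$ be the probability measure on $X_\la$ induced by Haar measure. The irreducible characters $s_\kappa$ (products of Schur functions) form an orthonormal basis of $\cO$.

\begin{defn}
The {\bf Plancherel measure} on $X_\la$ is
$$d\nu_\la=q^{(\la,\la)}g_\la(z)\,[dz],\qquad g_\la(z)=\prod_{a,b=1}^ng_{i_ai_b}(z_a/z_b)>0.$$
\end{defn}

By the Weyl integration formula, on $X_\la$ we have
\begin{equation}\label{e:nu}
d\nu_\la=\prod_{a<b}\xi_{i_ai_b}(z_a/z_b)\prod_a\frac{\xi_{i_a}\,dz_a}{2\pi\sqrt{-1}\,z_a}.
\end{equation}

Now treat the $z_a$ as variables, and let $\bV=\bV_\la=Uw_\la\subset W[z_1^{\pm1},\dots,z_n^{\pm1}]$. Let $B_\la$ be the tensor product of the crystals of the $V_{i_a}$. The next theorem was conjectured in \cite{K2} and proved in \cite{N} and \cite[\S4, \S6]{BN}.

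\begin{thm}\label{t:BN}
Over $\Q(q)$, the module $\bV$ is Kashiwara's extremal weight module of weight $\la$. It is a free $\cO$-module with a basis $\{w_p\}_{p\in B_\la}$, homogeneous in $z$, and $\bV[\la]=\cO w_\la$. Up to signs, the vectors $s_\kappa w_p$ form its global basis, and $\varepsilon_i(s_\kappa w_p)=\varepsilon_i(p)$. The Laurent polynomials $\ip{w_p(z),w_{p'}(z)}$ lie in $\cO$, and are congruent to $\delta_{pp'}$ modulo $q$.
\end{thm}

We make $\bV$ a unitary module by $(w,w')=\int\ip{w(z),w'(z)}[dz]$. Put $\bM=\M(\bV)$ and $\M(z)=\M(W(z))$. An element $p\in B_\la$ is a {\it restricted path} from $\La'$ to $\La$ if it has weight $\mu$ and $\varepsilon_i(p)\le\La'(h_i)$ for $0\le i\le r$.

\begin{lem}\label{l:paths}
For each restricted path $p$ there is a homogeneous rational vector $m_p\in\bM$ with $m_p\equiv w_p$ modulo $q$. For all $q$ and all $z\in\T^n$, the $w_p(z)$ form a basis of $W(z)$, and the $m_p(z)$ form a basis of $\M(z)$.
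\end{lem}

\begin{proof}
The evaluation map $\bV\to W(z)$ is onto, since $W(z)$ is irreducible. So the $w_p(z)$ form a basis. The space $\M(z)$ is the orthogonal complement in $W[\mu]$ of $\sum_if_i^{\La'(h_i)+1}W(z)$. By a standard property of global bases \cite[\S2]{K3}, the weight $\mu$ part of this sum is spanned by the $w_p(z)$ with $p$ not restricted. So we may take for $m_p$ the vectors of the basis dual to $\{w_p\}_{\wt p=\mu}$, multiplied by the Gram determinant.
\end{proof}

Define a Hermitian form on $\M(z)$ by
\begin{equation}\label{e:G}
G_z(m',m)=\sum_\ga q^{2(\La'+\rho,\ga)}\sum_{x\in V(\La)_\ga}\ip{\varphi_{m'}x,\varphi_mx}.
\end{equation}
We show in Lemma \ref{l:growth} that the series converges uniformly in $z$. The term $\ga=0$ gives $G_z(m,m)\ge\ip{m,m}$.

Give $\Hom(\M(z),W(z))$ the Hilbert--Schmidt inner product defined by $G_z$ and $\ip{\ ,\ }$, and let
$$\cH_\la=\int_{X_\la}^\oplus\Hom(\M(z),W(z))\ \frac{q^{-(\mu,\mu)}}{\chi_{\La'}}\,d\nu_\la(z).$$
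The {\it Fourier transform} $\widehat X_\la\in\cH_\la$ of $X\in\F$ is given by $\widehat X_\la(z):m\mapsto\pi_mX$.

We can now state the precise form of Theorem \ref{T2}.

\begin{thm}\label{t:main}
The Fourier transform extends to a unitary intertwiner of $\overline\F$ onto $\bigoplus_\la\cH_\la$. In particular, if $\{m_j(z)\}$ is a $G_z$-orthonormal basis of $\M(z)$, then for all $x,y\in U$,
\begin{equation}\label{e:parseval}
(xv,yv)=\frac{q^{-(\mu,\mu)}}{\chi_{\La'}}\sum_\la\int_{X_\la}\sum_j\ip{x\,m_j(z),\,y\,m_j(z)}\,d\nu_\la(z).
\end{equation}
\end{thm}

Theorem \ref{T2} follows from this and Lemma \ref{l:paths}.

\section{The $\lie{sl}_2$ Case}

This section is an illustration, and is not used in the proof. For $\lie{sl}_2$ we have $V_1=\C^2$ and $A(q)=(1-q^2)/(1+q^2)$. With $(z;p)=\prod_{k\ge0}(1-zp^k)$,
$$f_{11}(z)=\frac{(z;q^4)(q^4z;q^4)}{(q^2z;q^4)^2},\qquad\xi_1=q^{1/2}\frac{(q^4;q^4)^2}{(q^2;q^4)^2},\qquad\chi=\frac{(-q^2;q^2)}{(q^2;q^2)}.$$
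At level $\ell$, restricted paths are walks on $\{0,\dots,\ell\}$ from $\La'(h_1)$ to $\La(h_1)$ with $n$ steps $\pm1$. For $\ell=1$ there is at most one walk. So for the fundamental weights $\La_0,\La_1$ we get

\begin{cor}
For $i,j\in\{0,1\}$,
$$\overline{V(\La_i)\otimes V(-\La_j)}\ \cong\bigoplus_{n\equiv i-j\ ({\rm mod}\ 2)}\ \int^\oplus_{\T^n/S_n}\C^2(z_1)\otimes\dots\otimes\C^2(z_n)\,dz .$$
\end{cor}

The $n$-particle states of \cite{DFJMN,JM} (where $q$ has the opposite sign) are homomorphisms from $W(z)$ to the formal completion of $\F$. As $\dim\M(z)=1$, they are multiples of the adjoints of our maps $\pi_m$. Thus they are complete: there are no bound states, and no states with infinitely many particles.

\obs Here is a check of the constants. Let $Z_n=\int g_{n\omega_1}[dz]$. For $\mu=0$ and $x=y=1$, Theorem \ref{T1} says that $\chi=\sum_k\binom{2k}kq^{2k^2}Z_{2k}$. Integration over ${\rm U}(2)$ gives $Z_2=1+2q^2+4q^4+4q^6+\cdots$, and $Z_4=1+O(q^2)$. Both sides then begin with $1+2q^2+4q^4+8q^6+14q^8$.

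\section{The Two Point Function}

In this section and the next, $\la$ is fixed. We need estimates both for fixed $q$ and as $q\to0$. We write $C$ for constants independent of $q$. We write $C(q)$ for quantities which are finite for $0<q<1$ and are $O(q^{-C})$ as $q\to0$.

For $z,z'\in\T^n$, let $\theta_z$ denote the action of $\theta$ on $W(z)$. Define operators on $\End W$ by
$$\Theta_\nu(z,z')\,Y=\sum_{\theta\in U^-_\nu}\theta_z\,Y\,(\theta_{z'})^*,\qquad\Theta=\sum_\nu\Theta_\nu.$$
This is a power series in the variables $z'_b/z_a$, in which $\Theta_\nu$ has degree $\deg\nu$. Recall the Cauchy identity
\begin{equation}\label{e:cauchy}
\mathcal C(z,z'):=\prod_{a,b\,:\,i_a=i_b}(1-z_b'/z_a)^{-1}=\sum_{\kappa\ge0}\overline{s_\kappa(z)}\,s_\kappa(z'),
\end{equation}
where $\kappa$ runs over the tuples of partitions with at most $\la_i$ parts.

\begin{lem}\label{l:Theta}
We have $\Theta=\mathcal C\,\Theta^0$, where the degree $k$ part of $\Theta^0$ has norm at most $C(q)q^{k/2}$ on $\T^n\times\T^n$. If $Y\in\End W[\eta]\subset\End W$, then
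$$\Theta^0(z,z)\,Y=q^{(\eta,\eta)-(\la,\la)}\,g_\la(z)^{-1}\tr(Y)\cdot1_W.$$
\end{lem}

\begin{proof}
Let $Y=x\ip{x',\cdot}$, where $x,x'$ are weight vectors. By Lemma \ref{l:casimir}(b),
\begin{equation}\label{e:transpose}
\ip{w,(\Theta Y)w'}=q^{(\wt x,\wt x')}\ip{w\otimes x',\,\cS(x\otimes w')},
\end{equation}
where $\cS$ acts on $W(z)\otimes W(z')$. By the fusion rules and Proposition \ref{p:R}(a),
$$\cS=q^{-(\la,\la)}\,\mathcal C(z,z')\prod_{a,b}g_{i_ai_b}(z'_b/z_a)^{-1}\ \bar\cS,$$
where $\bar\cS$ is an ordered product of the $\bar\cS_{i_ai_b}(z_b'/z_a)$. All factors other than $\mathcal C$ are holomorphic and bounded by $C(q)$ for $|z_b'/z_a|\le q^{-1/2}$. The estimate follows from Cauchy's inequality.

At $z'=z$, the composition of $\bar\cS$ with the flip is an endomorphism of the irreducible module $W(z)\otimes W(z)$ which fixes $w_\la\otimes w_\la$. So $\bar\cS$ is the flip, and \eqref{e:transpose} gives the formula.
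\end{proof}

For $m\in\M(z)$ and $m'\in\M(z')$, the {\it two point function} is the formal sum $K=\sum_\ga K_\ga$, where
$$K_\ga=\sum_{x\in V(\La)_\ga}(\varphi_mx)\,\ip{\varphi_{m'}x,\cdot}\ \in\ \End W[\mu-\ga].$$
Since $\varphi_m$ and $\varphi_{m'}$ are $U^-$-linear, Lemma \ref{l:casimir}(a) gives
\begin{equation}\label{e:rec}
K_\beta=\sum_{\ga+\nu=\beta}q^{c(\ga)}\,\Theta_\nu K_\ga .
\end{equation}

\begin{lem}\label{l:growth}
We have $\|K_\ga\|\le C(q)(1+|\ga|)^C\|m\|\,\|m'\|$, with constants independent of $z,z',\La,\La'$. Consequently \eqref{e:G} converges uniformly in $z$. For the pair $(\La+k\rho,\La'+k\rho)$ with $k$ large we have $\M(z)=W[\mu]$, and $G_z\to\ip{\ ,\ }$ uniformly in $z$ as $k\to\infty$.
\end{lem}

\begin{proof}
By Lemma \ref{l:Theta}, $\|\Theta_\nu\|\le C(q)(1+|\nu|)^C$. Put $\sigma_k=\sum_{|\ga|<k}q^{2|\ga|}\|K_\ga\|$. Move the term $\ga=\beta$ of \eqref{e:rec} to the left, and use $c(\ga)\ge2|\ga|$. For $k\ge1$ we get
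$$\sum_{|\beta|=k}\|K_\beta\|\le C(q)k^C\sigma_k,\qquad\text{hence}\qquad\sigma_{k+1}\le\big(1+C(q)k^Cq^{2k}\big)\sigma_k.$$
The product of the factors on the right converges. It is $O(q^{-C})$ as $q\to0$, since only finitely many factors are unbounded and the product of the others tends to $1$. As $\sigma_1=\|m\|\,\|m'\|$, the estimate follows. The other statements follow from it, since $G_z(m',m)=\sum_\ga q^{2(\La'+\rho,\ga)}\tr K_\ga$ when $z'=z$.
\end{proof}

Next we introduce the vertex operators. For $m\in\bM$ and $w\in\bV$, define a formal vector $E_m(w)$, i.e., an element of the product of the spaces $V(\La)_\ga\otimes V(\La')_{\ga'}^\vee$, by
$$(E_m(w),X)=(w,\pi_mX)\qquad\text{for all }X\in\F.$$
It is $U$-linear in $w$ and antilinear in $m$. Also $E_m(sw)=E_{\bar sm}(w)$ for $s\in\cO$, where $\bar s$ is the complex conjugate on $\T^n$.

Since $w$ and $m$ are Laurent polynomials, for each $\ga'$ only finitely many $\ga$ occur in $E_m(w)$. So there is a unique linear map $\Psi_m(w):V(\La')\to V(\La)$ with
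\begin{equation}\label{e:Psi}
E_m(w)=(\Psi_m(w)\otimes1)\,\Omega .
\end{equation}
It is obtained by contracting $E_m(w)$ using the invariant pairing $V(-\La')\otimes V(\La')\to\C$ inverse to $\Omega$. Hence $w\otimes x\mapsto\Psi_m(w)x$ is a $U$-homomorphism $\bV\otimes V(\La')\to V(\La)$. These are the vertex operators of type II of \cite{DFJMN}.

For $m,m'\in\bM$ define an invariant sesquilinear form on $\bV$ by
$$H_{m,m'}(w,w')=q^{(\mu,\mu)-(\la,\la)}\int\ip{w(z),w'(z)}\,G_z\big(m'(z),m(z)\big)\,g_\la(z)^{-1}[dz].$$

\begin{prop}\label{p:limit}
Let $\zeta\in\cO$ be a monomial in which every $z_a$ has a negative exponent. For $x,x'\in V(\La')$ put
$$\epsilon_N=\big(\Psi_m(\zeta^Nw)x,\ \Psi_{m'}(\zeta^Nw')x'\big)-H_{m,m'}(w,w')\,(x,x').$$
\begin{enumerate}
\item For fixed $q$, $\epsilon_N\to0$ as $N\to\infty$.
\item Suppose that $m,m',w,w',x,x'$ are rational, and let $M>0$. Then for each sufficiently large $N$ we have $\epsilon_N=O(q^M)$ as $q\to0$.
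\end{enumerate}
\end{prop}

\begin{proof}
As a function of $w\otimes x$ and $w'\otimes x'$, $\epsilon_N$ is an invariant form on $\bV\otimes V(\La')$. We have
$$w\otimes f_ix=f_i(t_i^{-1}w\otimes x)-f_it_i^{-1}w\otimes x,$$
and $f_i^*$ does not increase the depth of the second tensor factor. By induction on the sum of the depths of $x$ and $x'$, $\epsilon_N$ is a finite linear combination of similar expressions with $x=x'=u_{\La'}$. This combination does not depend on $N$, and it is rational if the data are. So we may assume $x=x'=u_{\La'}$.

Let $K(z,z')$ be the two point function of $m(z)$ and $m'(z')$. Then
$$\big(\Psi_m(w)u_{\La'},\Psi_{m'}(w')u_{\La'}\big)=\sum_\ga\sum_{y\in V(\La)_\ga}(w,\varphi_my)(\varphi_{m'}y,w')=\iint\ip{w(z),K(z,z')w'(z')}\,[dz][dz'].$$
By homogeneity only finitely many $\ga$ contribute. Grade $K$ by $\deg\ga$; each degree contains finitely many nonzero $K_\ga$. By \eqref{e:rec} and Lemma \ref{l:Theta}, the integrand equals $\mathcal C(z,z')\,\psi(z,z')$, where
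$$\psi=\sum_{k\ge0}\psi_k=\Big\langle w(z),\ \Theta^0\Big(\sum_\ga q^{c(\ga)}K_\ga\Big)\,w'(z')\Big\rangle$$
and $\psi_k$ is the part of degree $k$.

By Theorem \ref{t:BN}, the integrand is symmetric in $z$ and in $z'$ separately. So is $\mathcal C$, and hence so is $\psi_k$. All exponents in the Laurent polynomial $\psi_k$ are at most $k+C$ in absolute value. By Lemmas \ref{l:Theta} and \ref{l:growth}, $|\psi_k|\le C(q)(1+k)^Cq^{k/2}$ on $\T^n\times\T^n$.

Write $\psi_k=\sum c^k_{\kappa\kappa'}s_\kappa(z)\overline{s_{\kappa'}(z')}$. Replacing $w,w'$ by $\zeta^Nw,\zeta^Nw'$ multiplies the integrand by $\overline{\zeta(z)}^N\zeta(z')^N$. By \eqref{e:cauchy}, this turns $\mathcal C$ into $\sum_{\kappa\in J_N}\overline{s_\kappa(z)}s_\kappa(z')$, where $J_N$ contains all $\kappa$ whose entries are at least $-N$. Therefore
$$\big(\Psi_m(\zeta^Nw)u_{\La'},\Psi_{m'}(\zeta^Nw')u_{\La'}\big)=\sum_k\sum_{\kappa\in J_N}c^k_{\kappa\kappa},\qquad\text{while}\qquad\int\psi(z,z)[dz]=\sum_k\sum_\kappa c^k_{\kappa\kappa}.$$
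The terms with $k\le N-C$ agree. For any $k$ there are at most $C(1+k)^C$ nonzero coefficients, each bounded by $\sup|\psi_k|$. So the two expressions differ by at most $C(q)\sum_{k>N-C}(1+k)^Cq^{k/2}$, and this bound has properties (a) and (b).

It remains to compute $\psi(z,z)$. We have $c(\ga)+(\mu-\ga,\mu-\ga)=(\mu,\mu)+2(\La'+\rho,\ga)$. So by Lemma \ref{l:Theta}, $\int\psi(z,z)[dz]=H_{m,m'}(w,w')$.
\end{proof}

\section{Proof of Theorem \ref{t:main}: Orthogonality}

Choose a translation in the affine Weyl group by a strictly antidominant element of the coroot lattice, and a reduced expression $s_{j_l}\cdots s_{j_1}$ for it. Each root $s_{j_1}\cdots s_{j_{k-1}}\alpha_{j_k}$ is then congruent modulo $\delta$ to a negative root of $\lie g$. Put
$$T=(T_{j_l}\cdots T_{j_1})^2\in\B .$$
It has norm at most $1$ and preserves weights of level zero.

Apply the factors of $T$ one at a time to the highest weight vector of $V_i(z)$. For weight reasons, each $T_j$ is applied to a vector killed by $f_j$, so it acts isometrically by a divided power of $e_j$. Hence $T_{j_l}\cdots T_{j_1}$ multiplies the vector by $\pm z^k$, where $k\delta$ is the total weight of these divided powers, and $k>0$. By \eqref{e:Ttensor}, there is a monomial $\zeta$ as in Proposition \ref{p:limit} such that
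\begin{equation}\label{e:Ttop}
Tw=\zeta^{-1}w,\qquad T^*w=\zeta w,\qquad T(w\otimes y)=Tw\otimes Ty
\end{equation}
for all $w\in\bV[\la]$ and all vectors $y$ of any integrable module.

\begin{prop}\label{p:orth}
The vectors $E_m(w)$ lie in $\overline\F$, and
$$\big(E_m(w),E_{m'}(w')\big)=\chi_{\La'}\,H_{m,m'}(w,w').$$
Vectors attached to different $\la$ are orthogonal.
\end{prop}

\begin{proof}
Put $E_N=E_m(\zeta^Nw_\la)$ and $H=H_{m,m}(w_\la,w_\la)$. We first show that $\|E_0\|^2=\chi_{\La'}H$. Let $P_R$ be the projection to the part where the second tensor factor has depth at most $R$. By \eqref{e:Psi} and Proposition \ref{p:limit}(a),
\begin{equation}\label{e:trunc}
\|P_RE_N\|^2=\sum_{|\ga|\le R}q^{2|\ga|}\sum_{x\in V(\La')_\ga}\|\Psi_m(\zeta^Nw_\la)x\|^2\ \longrightarrow\ \|P_R\Omega\|^2H\qquad(N\to\infty).
\end{equation}

For the upper bound, let $Y=P_R\Omega\in V(\La')\otimes V(-\La')$. Since $\Psi_m\otimes1$ is a homomorphism, it commutes with $T$. So \eqref{e:Ttop} gives
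$$T^NP_RE_N=T^N\big(\Psi_m(\zeta^Nw_\la)\otimes1\big)Y=\big(\Psi_m(w_\la)\otimes1\big)T^NY.$$
The vector $\Omega$ is invariant, so $T\Omega=\Omega$ and $\|T^NY-\Omega\|\le\|Y-\Omega\|$. Both $T^NY$ and $\Omega$ lie in the closure of $\bigoplus_\ga V(\La')_\ga\otimes V(\La')_\ga^\vee$. On this space $P_{R'}(\Psi_m(w_\la)\otimes1)$ involves only finitely many $\ga$, so it has a finite norm $c_{R'}$. Therefore
$$\|P_{R'}E_0\|\le\|T^NP_RE_N\|+c_{R'}\|T^NY-\Omega\|\le\|P_RE_N\|+c_{R'}\|P_R\Omega-\Omega\|.$$
Let $N\to\infty$, then $R\to\infty$, then $R'\to\infty$. We get $E_0\in\overline\F$ and $\|E_0\|^2\le\chi_{\La'}H$.

For the lower bound, note that $E_N=(T^*)^NE_0$ by \eqref{e:Ttop}. So $\|E_0\|\ge\|P_RE_N\|$, and \eqref{e:trunc} gives $\|E_0\|^2\ge\chi_{\La'}H$.

Polarizing in $m$ and using $E_m(sw_\la)=E_{\bar sm}(w_\la)$, we get the formula for $w,w'\in\bV[\la]$. An arbitrary $w$ has the form $yw_\la$ with $y\in\B$. So $E_m(w)=yE_m(w_\la)$ lies in $\overline\F$. Moving $y$ to the other side and projecting to weight $\la$ reduces the general formula to the case already proved.

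Finally, if $\la\ne\la'$, we may assume that $\la$ is not a weight of $\bV_{\la'}$. The same reduction then gives zero.
\end{proof}

\begin{cor}\label{c:iso}
There are isometric intertwiners $I_\la:\cH_\la\to\overline\F$, with mutually orthogonal images, such that $I_\la^*X=\widehat X_\la$ for all $X\in\F$. The image of $I_\la$ is the closed span of the $E_m(w)$.
\end{cor}

\begin{proof}
The measure defining $\cH_\la$ is $\varrho(z)[dz]$, where $\varrho=q^{(\la,\la)-(\mu,\mu)}g_\la/\chi_{\La'}$. For $w\in\bV$ and $m\in\bM$, consider the bounded section
$$\sigma_{w,m}(z)=\varrho(z)^{-1}\,w(z)\,G_z(m(z),\cdot).$$
These sections span an $\cO$-module, and their values span every fiber by Lemma \ref{l:paths}. As $\cO$ is dense in $L^2(X_\la)$, their span is dense in $\cH_\la$. Directly from the definitions,
$$(\sigma_{w,m},\sigma_{w',m'})=\chi_{\La'}H_{m,m'}(w,w'),\qquad(\sigma_{w,m},\widehat X_\la)=(w,\pi_mX)=(E_m(w),X).$$
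By Proposition \ref{p:orth}, we may put $I_\la\sigma_{w,m}=E_m(w)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}: Completeness}

Let $\Pi=1-\sum_\la I_\la I_\la^*$. This is an orthogonal projection of $\overline\F$ which commutes with $\B$ and kills all $E_m(w)$. It remains to prove that $\Pi=0$. Since $\F=\B v$, it is enough to show that $\Pi v=0$.

\subsection{Small $q$}

Let $\mathbb A\subset\Q(q)$ be the ring of functions regular at $0$. Let $(L,B)$ be the crystal basis of $\F$ over $\Q(q)$, i.e., the tensor product of the crystal bases of the two factors. The basis $B$ of $L/qL$ is orthonormal. Let $\#$ be the linear anti-involution of $\dot U$ which exchanges $e_i$ with $f_i$ and fixes the idempotents. For a rational element $x\in1_\la\dot U1_\mu$,
\begin{equation}\label{e:sharp}
x^*=q^{((\mu,\mu)-(\la,\la))/2}\,x^\#,
\end{equation}
as one checks on generators.

We use the following properties of the global basis $\{\bG(\cb)\}$ of $\dot U$ (\cite{K1}, \cite[Ch.~25]{L}; see the review in \cite[\S2]{K3}).
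\begin{itemize}
\item[(i)] The nonzero vectors $\bG(\cb)v$ form an $\mathbb A$-basis of $L$ which lifts $B$. This identifies $B$ with a union of components of the crystal of $\dot U1_\mu$.
\item[(ii)] Every component contains an extremal element.
\item[(iii)] The map $\#$ permutes the global basis. If $\cb\in B$, then $\varepsilon_i(\cb^\#)\le\La'(h_i)$ for all $i$.
\item[(iv)] For $\bG(\cb)\in1_\la\dot U$, the vector $\bG(\cb^\#)w_\la$ is nonzero exactly when $\cb$ is extremal. These vectors form the global basis of $\bV_\la$, compatibly with the crystal structures.
\end{itemize}
The inequality in (iii) is the usual description of $B$ inside $B(\infty)\otimes T_\mu\otimes B(-\infty)$, rewritten by the tensor product rule.

\begin{lem}\label{l:lift}
For every $\bar X\in L/qL$ and every $M>0$, there is a lift $X\in L$ of $\bar X$ with $\|\Pi X\|=O(q^M)$ as $q\to0$.
\end{lem}

\begin{proof}
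The classes $\bar X$ with this property form a subspace. It is stable under the Kashiwara operators, since these commute with $\Pi$ and have bounded norm as $q\to0$. By (ii) and the Weyl group action on the crystal, we may assume that $\bar X=\cb\in B$ is extremal, and that its weight $\la$ is dominant for $\lie g$.

By (iii), (iv) and Theorem \ref{t:BN}, $\bG(\cb^\#)w_\la=\pm s_\kappa w_p$ for a restricted path $p$. With the same sign, put
$$m=\pm q^{((\la,\la)-(\mu,\mu))/2}s_\kappa m_p\in\bM,$$
and define $E_N$ and $H$ as in the proof of Proposition \ref{p:orth}. If $\cb'\in B$ has weight $\la$, then by \eqref{e:sharp}, (iv) and Theorem \ref{t:BN},
$$\big(E_0,\bG(\cb')v\big)=\big(w_\la,\bG(\cb')m\big)=\big(\bG(\cb'^{\#})w_\la,\ \pm s_\kappa m_p\big)\in\delta_{\cb\cb'}+q\mathbb A .$$
For other $\cb'$ the left side is zero. So by (i), all components of $E_0$ lie in $L$, and $E_0\equiv\cb$ modulo $q$.

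By \eqref{e:T}, $T$ and $T^*$ preserve $L$. Apply the factors $T_j^*$ of $(T^*)^N$ to $\cb$ one at a time. At each step the weight is nonnegative on $h_j$. Since $\cb$ is extremal, the element is at the top of its $j$-string, and $T_j^*$ sends it to the bottom. Thus $\cb_N=(T^*)^N\cb$ is an element of $B$ obtained from $\cb$ by operators $\tilde f_j$, and $T^N\cb_N=\cb$. The operators $\tilde f_j$ do not increase the depth of the second tensor factor. So if $R$ is at least that depth for $\cb$, then for every $N$ the vector $P_RE_N\in L$ lifts $\cb_N$, and $X=T^NP_RE_N$ lifts $\cb$.

Now $\Pi E_N=0$, and $\|E_N\|^2=\|\Omega\|^2H$ by Proposition \ref{p:orth}. Hence
$$\|\Pi X\|^2\le\|E_N-P_RE_N\|^2=\big(\|\Omega\|^2-\|P_R\Omega\|^2\big)H+\big(\|P_R\Omega\|^2H-\|P_RE_N\|^2\big).$$
By Lemma \ref{l:growth}, $H\le C(q)$, so the first term is $O(q^{2M})$ for $R$ large. Fix such an $R$. The second term is then $O(q^{2M})$ for $N$ large, by \eqref{e:trunc} and Proposition \ref{p:limit}(b).
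\end{proof}

\begin{cor}\label{c:small}
For every $M$ we have $\|\Pi v\|=O(q^M)$ as $q\to0$.
\end{cor}

\begin{proof}
We prove this for all $X\in L$ by induction on $M$. It is clear for $M=0$. For the inductive step, use the lemma to write $X=X'+qX''$ with $\|\Pi X'\|=O(q^{M+1})$ and $X''\in L$.
\end{proof}

\subsection{The total mass}

Put $Z_\la(q)=\int g_\la\,[dz]$ and
$$S(q)=\sum_\la q^{(\la,\la)-(\mu,\mu)}\dim W_\la[\mu]\ Z_\la(q).$$
The exponents which occur are nonnegative integers. The definition of $g_\la$ makes sense for complex $q$ with $|q|<1$.

\begin{lem}\label{l:holo}
On a complex neighborhood of $[0,1)$, the functions $Z_\la(q)$ are locally bounded, uniformly in $\la$, and $S(q)$ is holomorphic.
\end{lem}

\begin{proof}
Let $p_k\in\C^r$ be the vector with coordinates $p_{k,i}=\sum_{i_a=i}z_a^k$. Then
$$g_\la=\exp\sum_{k>0}\frac1k\,\bar p_k^{\,t}\big(1-A(q^k)\big)p_k .$$
Let $q_0\in[0,1)$. All the matrices $A(q_0^k)$ are positive definite, and $A(q^k)-1=O(|q|^k)$. So there are numbers $0\le\eta_k<1$ with $\sum\eta_k<\infty$, such that ${\rm Re}\,A(q^k)\ge1-\eta_k$ for all $k$ and all complex $q$ near $q_0$. For such $q$,
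$$|Z_\la(q)|\le\prod_{i=1}^r\int_{{\rm U}(\la_i)}\exp\Big(\sum_k\frac{\eta_k}k\,|\tr u^k|^2\Big)du .$$
We now use the moment bound $\int\prod_k|\tr u^k|^{2a_k}du\le\prod_kk^{a_k}a_k!$, as in \cite{DS}. It holds for unitary groups of any size. Indeed, by the Frobenius formula the integral is a partial sum of squares of characters of a symmetric group on one conjugacy class, and the full sum is the order of the centralizer.

Expanding the exponential, we get $|Z_\la(q)|\le\prod_k(1-\eta_k)^{-r}$. Since $\dim W_\la\le C^n$ and $(\la,\la)\ge n^2/C$, the series $S$ converges locally uniformly.
\end{proof}

Let $\Pi_k$ be the projection $\Pi$ for the module $\F_k$.

\begin{prop}\label{p:mass}
For all $0<q<1$ we have $S(q)=\chi$, and $\|\Pi_kv_k\|\to0$ as $k\to\infty$.
\end{prop}

\begin{proof}
By Corollary \ref{c:iso},
\begin{equation}\label{e:mass}
\chi_{\La'+k\rho}\big(1-\|\Pi_kv_k\|^2\big)=q^{-(\mu,\mu)}\sum_\la\int\sum_j\ip{m_j(z),m_j(z)}\,d\nu_\la(z),
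\end{equation}
where the $m_j(z)$ are orthonormal for the form $G_z$ attached to $\F_k$. Since $G_z\ge\ip{\ ,\ }$, the inner sum is at most $\dim W_\la[\mu]$. It tends to this number as $k\to\infty$, by Lemma \ref{l:growth}. Hence \eqref{e:mass} is at most $S$, and it tends to $S$ by dominated convergence. It follows that
$$\chi_{\La'+k\rho}\big(1-\|\Pi_kv_k\|^2\big)\le S\le\chi\qquad\text{for all }k.$$

Given $M$, choose $k$ with $\chi_{\La'+k\rho}=\chi+O(q^M)$. Corollary \ref{c:small}, applied to $\F_k$, shows that $\chi-S=O(q^M)$. So $\chi-S$ vanishes to infinite order at $q=0$. By Lemma \ref{l:holo} it vanishes on $[0,1)$. Since \eqref{e:mass} tends to $S=\chi$, we get $\|\Pi_kv_k\|\to0$.
\end{proof}

\subsection{End of the proof}

\begin{lem}\label{l:disjoint}
If $J:\overline\F\to\int^\oplus_{X_\la}W(z)[dz]$ is an intertwiner, then $J\,\Pi=0$.
\end{lem}

\begin{proof}
The conditions defining $\M(M)$ say that a vector is killed by finitely many projections in $\B$, and these projections kill $v$. So $m(z)=(Jv)(z)$ lies in $\M(z)$ for almost all $z$. Since $\F=\B v$, for each $X\in\F$ we have
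$$(JX)(z)=\pi_{m(z)}X=\widehat X_\la(z)\,m(z)\qquad\text{almost everywhere}.$$
Let $Q_c$ be multiplication by the characteristic function of the set where $G_z(m(z),m(z))\le c$. On this set, evaluation at $m(z)$ is a bounded operator $J_c$ defined on $\cH_\la$. We have $Q_cJ=J_cI_\la^*$ on $\F$, hence on $\overline\F$. So $Q_cJ\,\Pi=0$ for all $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Corollary \ref{c:iso}, the image of $1-\Pi_k$ is a direct sum of representations of the form $\int^\oplus W(z)[dz]$. Apply Lemma \ref{l:disjoint} to the components of the intertwiner $(1-\Pi_k)D_k^*$. We get $(1-\Pi_k)D_k^*\,\Pi=0$, that is, $\Pi D_k=\Pi D_k\Pi_k$. By Lemma \ref{l:D},
$$\|\Pi v\|=\|\Pi D_kv_k\|\le\chi^{1/2}\,\|\Pi_kv_k\|.$$
The right side tends to zero by Proposition \ref{p:mass}. So $\Pi=0$, and $\bigoplus I_\la$ is unitary. Its inverse is the Fourier transform, by Corollary \ref{c:iso}.
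\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $\mu=\La-\La'$, apply \eqref{e:parseval} to $\F_k$, and let $k\to\infty$. The left side tends to $(x1_\mu,y1_\mu)$ by \eqref{e:lusztig}. By Lemma \ref{l:growth}, the sum over $j$ tends to $\tr(1_\mu x^*y|_{W(z)})$.

For fixed $q,x,y$, this sum is bounded by $\dim W$ times the norms of $x$ and $y$ on $W(z)$, and so grows at most exponentially in $n$. By Lemma \ref{l:holo}, the total mass of $\nu_\la$ is bounded by a constant times $q^{(\la,\la)}$. So we may pass to the limit under the sum and the integral. It remains to use \eqref{e:nu}, and to note that the trace does not depend on the order of the tensor factors.
\end{proof}

\end{document}
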